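\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,mathtools,enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Cst}{\mathrm C^*}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\UHF}{\mathbb M}
\newcommand{\K}{\mathrm K}
\newcommand{\KK}{\mathrm{KK}}
\newcommand{\T}{\mathfrak T}
\newcommand{\B}{\mathfrak B}
\newcommand{\Rt}{\mathfrak C}
\newcommand{\D}{\mathfrak D}
\newcommand{\Sub}{\mathfrak S}
\newcommand{\id}{\mathrm{id}}
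\newcommand{\into}{\rightarrowtail}
\newcommand{\prto}{\twoheadrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}

\title[UCTs for $\Cst$-algebras with finitely many ideals]{Universal coefficient theorems for $\Cst$-algebras with finitely many ideals and for finite group actions on them}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the finite topological spaces over which finitely many K-theory groups classify the objects in the bootstrap class. They are the spaces whose comparability graph has all eigenvalues greater than~$-2$. For them, we prove a Universal Coefficient Theorem whose invariant is indexed by the positive roots of an ADE root system. The same criterion holds for actions of any finite group once the group order is inverted.
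\end{abstract}

\maketitle

\section{Introduction}

Rosenberg and Schochet~\cite{RS} showed that the two groups $\K_0$ and~$\K_1$ control the Kasparov theory of the $\Cst$-algebras in the bootstrap class. Their Universal Coefficient Theorem (UCT) expresses $\KK$-groups through K-theory and implies that K-theory determines such an algebra up to $\KK$-equivalence. This is the topological half of the classification of Kirchberg algebras.

For $\Cst$-algebras with more structure, one looks for a finite list of K-theory groups that plays the same role. For group actions, K\"ohler~\cite{Koehler} found such a list for groups of prime order. Meyer and Nadareishvili found one for cyclic groups of square-free order~\cite{MNa2}, and for all finite groups after inverting the group order~\cite{MNa1}. These results classify outer actions on simple algebras.

To treat algebras with finitely many ideals, one needs Kasparov theory over a finite $T_0$-space~$X$. Here the natural list is filtrated K-theory. Meyer and Nest~\cite{MNfilt} proved that it satisfies a UCT if the ideals are totally ordered. They also found a four-point space over which it is not a complete invariant, and they repaired this by adding one more K-theory group. Their work left open which finite spaces admit such a finite repair. Bentmann~\cite{Bthesis} treated further four-point spaces. Bentmann and K\"ohler~\cite{BK} showed that filtrated K-theory itself suffices exactly for the accordion spaces. For unique path spaces, Bentmann and Meyer~\cite{BM} gave a classification that uses an obstruction class in addition to K-theory. General criteria for a given invariant to satisfy a UCT are developed in~\cite{DSS}.

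This article decides the existence of a finite invariant for every finite space. Let $U_x$ be the minimal open neighbourhood of $x\in X$, and write $x\le y$ if $y\in U_x$. The \emph{comparability graph} of~$X$ joins two distinct points if they are comparable. We call~$X$ \emph{positive} if all eigenvalues of the adjacency matrix of this graph are greater than~$-2$. Equivalently, the quadratic form
\[
  q_X(v)=\sum_{x\le y}v_xv_y,\qquad v\in\Z^X,
\]
is positive definite. Let $\B(X)\subseteq\KK(X)$ be the bootstrap class. Its \emph{finite} objects are those built from the standard generators by finitely many suspensions, cones and retracts. A \emph{finite invariant} is a functor
\[
  U_\D(A)=\bigl(\KK_*(X;D,A)\bigr)_{D\in\D}
\]
for a finite set~$\D$ of finite objects. Its values are regarded as modules over the category ring of~$\D$, so that all natural maps between these groups are part of the invariant. Filtrated K-theory and its refinements mentioned above are of this form. An invariant \emph{classifies} a class of objects if objects in this class with isomorphic invariants are $\KK(X)$-equivalent. Our main result is:

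\begin{theorem}\label{the:criterion}
For a finite $T_0$-space~$X$, the following are equivalent:
\begin{enumerate}
\item $X$ is positive;
\item there is a finite invariant~$U_\D$ such that $\D$ generates $\B(X)$ and $U_\D(A)$ has a projective resolution of length~$1$ for all $A\in\B(X)$;
\item some finite invariant classifies $\B(X)$;
\item some finite invariant classifies the objects $A\in\B(X)$ for which all the groups $\K_*(A(U_x))$ are finite.
\end{enumerate}
\end{theorem}

In the positive case, there is a canonical choice of invariant.

\begin{theorem}\label{the:UCT}
Let $X$ be positive. Let $\Rt_X$ be a set of representatives, up to $\KK(X)$-equivalence and suspension, for the finite objects~$C$ with $\KK_*(X;C,C)\cong\Z$. Then $\Rt_X$ is finite, in bijection with the pairs~$\pm v$ of vectors in~$\Z^X$ with $q_X(v)=1$. Let $\Lambda$ be its category ring and $U=U_{\Rt_X}$. For $A\in\B(X)$ and $B\in\KK(X)$, there is a natural short exact sequence
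\[
  \Ext^1_\Lambda\bigl(U(\Sigma A),U(B)\bigr)\into\KK_*(X;A,B)\prto\Hom_\Lambda\bigl(U(A),U(B)\bigr).
\]
If $B\in\B(X)$, every isomorphism $U(A)\cong U(B)$ lifts to a $\KK(X)$-equivalence. The range of~$U$ on $\B(X)$ consists of the countable exact $\Z/2$-graded $\Lambda$-modules. No proper subset of~$\Rt_X$ classifies $\B(X)$.
\end{theorem}

Exactness refers to one six-term sequence for each $C\in\Rt_X$, see Definition~\ref{def:exact}. The vectors with $q_X(v)=1$ form a root system of type ADE. Accordion spaces have type~A. The space of Meyer and Nest has type~$\mathrm D_4$, which explains why they needed twelve groups. The smallest space that is not positive is the four-point pseudo-circle. Together with Kirchberg's classification theorem, we get a classification of the stable, $\mathcal O_\infty$-absorbing, separable, nuclear $\Cst$-algebras in the bootstrap class with a given positive primitive ideal space (Corollary~\ref{cor:classification}).

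The criterion persists in the presence of a finite group, which may permute the ideals. An object is \emph{$|G|$-divisible} if multiplication by~$|G|$ on it is invertible.

\begin{theorem}\label{the:groups}
Let a finite group~$G$ act on~$X$. The $|G|$-divisible objects in the equivariant bootstrap class $\B^G(X)$ are classified by a finite invariant if and only if $X$ is positive. In that case, there is a finite invariant with projective resolutions of length~$1$, which gives a UCT for $\KK^G_*(X;A,B)$ whenever $A$ and~$B$ are $|G|$-divisible and $A\in\B^G(X)$.
\end{theorem}

For a one-point space, such a UCT is the main result of~\cite{MNa1}. Without inverting~$|G|$, positivity is still necessary, but we do not decide when it is sufficient; see Remark~\ref{rem:integral}.

Several ingredients are adapted from earlier work. Reflections of quivers are due to Bernstein, Gelfand and Ponomarev~\cite{BGP}, and the lattices in Section~\ref{sec:quivers} are the exceptional lattices of Crawley-Boevey~\cite{CB}. The induction in Section~\ref{sec:positive} is modelled on one-point extensions of algebras~\cite{BL}. Two arguments follow Meyer and Nest~\cite{MNfilt}: the use of a nilpotent ideal to recognise projective modules, and the use of a nonzero product of two phantom maps to produce inequivalent objects. Positive quadratic forms of posets are studied in~\cite{GS}, and the graphs with least eigenvalue greater than~$-2$ are classified in~\cite{DC}. We do not need these two results.

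Section~\ref{sec:prelim} collects preliminaries. Sections \ref{sec:quivers} and~\ref{sec:Dynkin} prove a UCT for triangulated categories that are generated by a Dynkin quiver. Section~\ref{sec:positive} finds such a quiver in $\B(X)$ if $X$ is positive. Section~\ref{sec:negative} rules out finite invariants otherwise and completes the proofs of Theorems \ref{the:criterion} and~\ref{the:UCT}. Section~\ref{sec:groups} treats group actions.

\section{Some preliminaries}\label{sec:prelim}

\subsection{Homological algebra in triangulated categories}

Let $\T$ be a triangulated category with countable coproducts and $\Sigma^2\cong\id$. We write $\T_*(A,B)$ for its $\Z/2$-graded morphism groups. By a \emph{suspension} of~$A$ we mean an object isomorphic to $A$ or~$\Sigma A$. An object~$D$ is \emph{compact} if $\T_*(D,{-})$ commutes with countable coproducts and has countable values.

Let $\D$ be a finite set of compact objects. Let $\langle\D\rangle$ be the localising subcategory it generates, and let $\add\D$ consist of the finite direct sums of suspensions of its objects. A \emph{$\D$-module} is a graded right module over the category ring of~$\D$. Equivalently, it is a contravariant additive functor on $\add\D$ that is compatible with suspension. Each $A\in\T$ gives the module $U_\D(A)=\T_*({-},A)$, and the modules $h_D=U_\D(D)$ for $D\in\D$ are projective. A morphism~$f$ is a \emph{phantom map} if $U_\D(f)=0$. We use the following standard results; see \cite[Theorem~4.4]{MNhom}, \cite[Section~4]{MNfilt} and \cite[Proposition~2.3]{BM}.

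\begin{theorem}\label{the:abstract}
Let $A\in\langle\D\rangle$.
\begin{enumerate}
\item The module $U_\D(A)$ has a projective resolution of length~$1$ if and only if there is an exact triangle $F_1\to F_0\to A\to\Sigma F_1$ whose last map is phantom and where $F_0,F_1$ are retracts of countable coproducts of objects in $\add\D$.
\item In that case, there is a natural short exact sequence
\[
  \Ext^1\bigl(U_\D(\Sigma A),U_\D(B)\bigr)\into\T_*(A,B)\prto\Hom\bigl(U_\D(A),U_\D(B)\bigr)
\]
for all $B\in\T$. If $B\in\langle\D\rangle$, then any isomorphism $U_\D(A)\cong U_\D(B)$ lifts to an isomorphism $A\cong B$.
\item A countable module with a projective resolution of length~$1$ is the invariant of an object of $\langle\D\rangle$, namely, of the cone of a lift of the resolution.
\end{enumerate}
\end{theorem}

For an integer~$\ell$, let $A/\ell$ be the cone of $\ell\cdot\id_A$. If $\T_*(A,B)$ is finitely generated, let $\chi(A,B)=\rank\T_0(A,B)-\rank\T_1(A,B)$. This is additive on exact triangles in each variable.

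\subsection{The bootstrap class over a finite space}

We recall some facts from~\cite{MNboot}. A $\Cst$-algebra over~$X$ is a $\Cst$-algebra~$A$ with a continuous map from its primitive ideal space to~$X$. An open subset $U\subseteq X$ then gives an ideal $A(U)$. The Kasparov category $\KK(X)$ of separable $\Cst$-algebras over~$X$ is triangulated, has countable coproducts, and satisfies Bott periodicity. Let $R_x$ be the algebra~$\C$, placed at the point~$x$. Then
\[
  \KK_*(X;R_x,A)\cong\K_*(A(U_x)).
\]
So $R_x$ is compact, and
\begin{equation}\label{eq:incidence}
  \KK_*(X;R_x,R_y)=\begin{cases}\Z\cdot e_{xy}&\text{if }x\le y,\\0&\text{otherwise.}\end{cases}
\end{equation}
Here $e_{xy}$ is the class of the identity map of~$\C$. It is even, and $e_{yz}\circ e_{xy}=e_{xz}$.

The \emph{bootstrap class} $\B(X)$ is the localising subcategory generated by the objects~$R_x$. The \emph{finite} objects form the thick subcategory generated by them. They are compact, and the morphism groups between them are finitely generated.

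\section{Quivers in a triangulated category}\label{sec:quivers}

Let $Q$ be a finite quiver without oriented cycles.

\begin{definition}
A \emph{$Q$-system}~$P$ in~$\T$ consists of a compact object~$P_i$ for each vertex~$i$ and a morphism $a\colon P_i\to P_j$ for each arrow $a\colon i\to j$, such that the paths from $i$ to~$j$ form a $\Z$-basis of $\T_*(P_i,P_j)$.
\end{definition}

A module over~$P$ consists of graded groups~$M_i$ with a map $M_j\to M_i$ for each arrow $i\to j$. It has the standard resolution
\begin{equation}\label{eq:standard}
  \bigoplus_{a\colon i\to j}M_j\otimes h_{P_i}\into\bigoplus_iM_i\otimes h_{P_i}\prto M.
\end{equation}
We call $M$ a \emph{lattice} if all $M_i$ are finitely generated and free. Then \eqref{eq:standard} is a projective resolution, so that Theorem~\ref{the:abstract} applies.

\begin{definition}
A \emph{root} of~$P$ is an object $C\in\langle P\rangle$ such that $\T_*(C,C)\cong\Z$ and $U_P(C)$ is a lattice.
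\end{definition}

For instance, each~$P_i$ is a root. Any root is the cone of a morphism in $\add P$.

\begin{lemma}\label{lem:brick}
Let $C$ be a root and $M=U_P(C)$. Then $M$ is concentrated in one parity, and $M/\ell M$ is indecomposable for each prime~$\ell$.
\end{lemma}

\begin{proof}
The group $\Hom(M,M)$ is nonzero and torsion-free. By Theorem~\ref{the:abstract}, it is a quotient of $\T_*(C,C)=\Z$. Hence $\Hom(M,M)=\Z$ and $\Ext^1(M,M)=0$. The projection onto the even part is an endomorphism, so it is $0$ or~$1$. By~\eqref{eq:standard}, there is an exact sequence of free abelian groups
\[
  \Z\into\bigoplus_i\Hom(M_i,M_i)\prto\bigoplus_{a\colon i\to j}\Hom(M_j,M_i).
\]
It remains exact modulo~$\ell$. So the endomorphism ring of $M/\ell M$ is~$\F_\ell$.
\end{proof}

Let $i$ be a source of~$Q$, that is, no arrow ends at~$i$. Then $U_P(P_i)$ is~$\Z$ at~$i$ and zero elsewhere. The arrows starting at~$i$ define a morphism~$f$, which we complete to an exact triangle
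\begin{equation}\label{eq:reflection}
  P_i\xrightarrow{f}E\xrightarrow{g}P_i^+\to\Sigma P_i,\qquad E=\bigoplus_{a\colon i\to j}P_j.
\end{equation}
Let $Q^+$ be the quiver with the arrows at~$i$ reversed. Let $P^+$ be obtained from~$P$ by replacing $P_i$ by~$P_i^+$ and using the components of~$g$ for the new arrows. We call $P^+$ the \emph{reflection} of~$P$ at~$i$. It generates the same triangulated subcategory as~$P$.

\begin{lemma}\label{lem:reflection}
\begin{enumerate}
\item $P^+$ is a $Q^+$-system.
\item If $C$ is a root of~$P$ and not a suspension of~$P_i$, then $f^*\colon\T_*(E,C)\to\T_*(P_i,C)$ is surjective.
\item $P$ and~$P^+$ have the same roots.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k\ne i$. Since $\T_*(P_k,P_i)=0$, the map~$g$ induces an isomorphism $\T_*(P_k,E)\cong\T_*(P_k,P_i^+)$. So the paths from $k$ to~$i$ in~$Q^+$ form a basis of this group. Each path from $i$ to~$k$ in~$Q$ has a unique first arrow. Hence $f^*\colon\T_*(E,P_k)\to\T_*(P_i,P_k)$ is bijective, and $\T_*(P_i^+,P_k)=0$. Finally, $\T_*(P_i^+,E)=0$ and $\T_*(E,P_i)=0$ imply
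\[
  \T_*(P_i^+,P_i^+)\cong\T_*(P_i^+,\Sigma P_i)\cong\T_*(\Sigma P_i,\Sigma P_i)=\Z.
\]

(2) Let $M=U_P(C)$. If $f^*$ is not surjective, then it is not surjective modulo some prime~$\ell$. A complement to its image in $M_i/\ell M_i$ is a direct summand of the module $M/\ell M$, because $i$ is a source. By Lemma~\ref{lem:brick}, $M$ is then~$\Z$ at~$i$ and zero elsewhere. So $C$ is a suspension of~$P_i$ by Theorem~\ref{the:abstract}.

(3) For any~$C$, there is a long exact sequence
\[
  \dotsb\to\T_*(P_i^+,C)\xrightarrow{g^*}\T_*(E,C)\xrightarrow{f^*}\T_*(P_i,C)\to\dotsb.
\]
Let $C$ be a root of~$P$. By~(2), the group $\T_*(P_i^+,C)$ is either the kernel of~$f^*$ or, if $C$ is a suspension of~$P_i$, isomorphic to~$\Z$. So $C$ is a root of~$P^+$.

Conversely, let $C$ be a root of~$P^+$ and $M=U_{P^+}(C)$. If $g^*$ is split injective, then $\T_*(P_i,C)=\coker g^*$ is finitely generated and free. Otherwise, $g^*$ has a nonzero kernel modulo some prime~$\ell$. This kernel is a direct summand of the module $M/\ell M$, because $i$ is a sink of~$Q^+$. By Lemma~\ref{lem:brick}, $M$ is~$\Z$ at~$i$ and zero elsewhere, and then $\T_*(P_i,C)\cong\Z$. In both cases, $C$ is a root of~$P$.
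\end{proof}

The \emph{Tits form} of~$Q$ is $q_Q(d)=\sum_id_i^2-\sum_{a\colon i\to j}d_id_j$. It is positive definite if and only if $Q$ is \emph{Dynkin}, that is, a disjoint union of diagrams of type A, D or~E. Then the integer vectors with $q_Q(d)=1$ form the corresponding root system. For a root~$C$ of~$P$, let $d(C)=(\chi(P_j,C))_j$.

\begin{proposition}\label{pro:roots}
Let $Q$ be Dynkin. Each root of~$P$ is a suspension of the object at a source in some system obtained from~$P$ by reflections. The map $C\mapsto\pm d(C)$ is a bijection from the roots of~$P$, up to suspension, to the pairs~$\pm d$ with $q_Q(d)=1$. If $C,C'$ are roots, then $\T_*(C,C')$ is finitely generated and free.
\end{proposition}

\begin{proof}
We follow~\cite{BGP}. By~\eqref{eq:reflection}, a reflection at~$i$ changes $d(C)$ by the simple reflection~$s_i$ in the Weyl group. Number the vertices $1,\dotsc,n$ so that all arrows increase the number, and reflect at $1,2,\dotsc,n,1,2,\dotsc$ in turn. Each vertex is a source when it is used. One round acts on vectors by the Coxeter element $c=s_n\dotsm s_1$. This has finite order~$h$ and no nonzero fixed vector. Thus $\sum_{k=0}^{h-1}c^kd=0$ for all~$d$, so that no nonzero vector stays nonnegative throughout the process.

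Let $C$ be a root. After suspending it, we may assume that $U_P(C)$ is even, so that $d(C)$ is nonnegative and nonzero. By Lemma~\ref{lem:reflection}, this remains so under a reflection unless $C$ is the object at the source being used. So $C$ must be this object at some step, and this is the first step at which the vector ceases to be nonnegative. This proves the first claim. It also shows that $d(C)$ is in the Weyl orbit of a simple root and determines~$C$.

Conversely, let $d$ be a positive root vector. At the first step at which it turns negative, it is the simple root at the current source. The object at that source is a root~$C$ of~$P$ with $d(C)=d$.

For the last claim, pass to a system that contains a suspension of~$C$ and use that $C'$ is a root of this system.
\end{proof}

\begin{lemma}\label{lem:cone}
Let $Q$ be Dynkin and let $C,C'$ be roots. Assume that $\T_*(C',C)=0$ and that $\T_*(C,C')\cong\Z$ is generated by $u\colon C\to C'$. Then the cone~$N$ of~$u$ is a root.
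\end{lemma}

\begin{proof}
By Proposition~\ref{pro:roots}, we may assume that $C=P_i$ for a source~$i$. Then $U_P(N)$ is zero at~$i$ and agrees with $U_P(C')$ at the other vertices. So it is a lattice. Since $\T_*(C,N)=0$ and $\T_*(C',C)=0$, we get $\T_*(N,N)\cong\T_*(C',N)\cong\T_*(C',C')=\Z$.
\end{proof}

\section{A UCT for Dynkin quivers}\label{sec:Dynkin}

Throughout this section, $P$ is a $Q$-system for a Dynkin quiver~$Q$, and $\Rt$ is a set of representatives for its roots up to suspension. This set is finite, and $\langle\Rt\rangle=\langle P\rangle$. By Proposition~\ref{pro:roots}, each $C\in\Rt$ is the first object in a suspension of a triangle of the form~\eqref{eq:reflection}. We fix one such triangle
\begin{equation}\label{eq:mesh}
  C\xrightarrow{f_C}E_C\to C^+\to\Sigma C.
\end{equation}
It lies in $\add\Rt$ and satisfies $\T_*(E_C,C)=0$. By Lemma~\ref{lem:reflection}, any morphism, of either parity, from~$C$ to another object of~$\Rt$ factors through~$f_C$. Consequently,
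\begin{equation}\label{eq:loops}
  \T_*(C',C)\circ\T_*(C,C')=0\qquad\text{for }C\ne C'\text{ in }\Rt.
\end{equation}
So the morphisms between different objects of~$\Rt$ span an ideal~$\mathfrak N$ in the category ring. It is nilpotent, because a product of $|\Rt|$ such morphisms visits some object twice.

\begin{definition}\label{def:exact}
A $\Rt$-module is \emph{exact} if it maps each triangle~\eqref{eq:mesh} to a six-term exact sequence.
\end{definition}

Modules of the form $U_\Rt(A)$ are exact, and so is the kernel of a surjection between exact modules. The \emph{top} of a module~$M$ is $\overline M=M/M\mathfrak N$. It vanishes only if $M=0$, because $\mathfrak N$ is nilpotent. The factorisation property of~$f_C$ gives
\[
  \overline M(C)=\coker\bigl(M(E_C)\to M(C)\bigr).
\]
If $M$ is exact, then also
\begin{equation}\label{eq:top}
  \overline M(C)\cong\ker\bigl(M(\Sigma^{-1}C^+)\to M(\Sigma^{-1}E_C)\bigr).
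\end{equation}
The first formula is right exact in~$M$ and the second one is left exact. So passing to tops preserves short exact sequences of exact modules.

We shall need coefficients. Let $S$ be a countable Dedekind domain or field. An \emph{$S\Rt$-module} is a $\Rt$-module with values in graded $S$-modules.

\begin{lemma}\label{lem:projective}
Let $M$ be an exact $S\Rt$-module such that each $M(C)$ is projective over~$S$. Then $M\cong\bigoplus_{C\in\Rt}\overline M(C)\otimes_\Z h_C$, and this is a projective $S\Rt$-module.
\end{lemma}

\begin{proof}
Submodules of projective $S$-modules are projective. So $\overline M(C)$ is projective over~$S$ by~\eqref{eq:top}, and $F=\bigoplus_C\overline M(C)\otimes h_C$ is a projective $S\Rt$-module. It is exact, because $h_C$ maps each triangle~\eqref{eq:mesh} to an exact sequence of free abelian groups, which remains exact after tensoring.

Choose $S$-linear sections $\overline M(C)\to M(C)$. They induce a module map $\pi\colon F\to M$. The top of~$h_C$ is~$\Z$ at~$C$ and zero elsewhere, so $\pi$ induces an isomorphism on tops. Its cokernel has zero top and therefore vanishes. Then its kernel is exact and has zero top as well. So $\pi$ is an isomorphism.
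\end{proof}

\begin{proposition}\label{pro:range}
Any countable exact $S\Rt$-module has a projective resolution of length~$1$. For a countable $\Rt$-module~$M$, the following are equivalent:
\begin{enumerate}
\item $M\cong U_\Rt(A)$ for some $A\in\langle P\rangle$;
\item $M\cong U_\Rt(A)$ for some $A\in\T$;
\item $M$ is exact;
\item $M$ has a projective resolution of length~$1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Map a countable sum of shifts of the modules $S\otimes h_C$ onto the given exact module. The kernel is exact. Its values are submodules of free $S$-modules by Proposition~\ref{pro:roots}. So it is projective by Lemma~\ref{lem:projective}. For $S=\Z$, this is the implication (3)$\Rightarrow$(4). The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) are clear, and (4)$\Rightarrow$(1) is part of Theorem~\ref{the:abstract}.
\end{proof}

In particular, exactness does not depend on the choice of the triangles~\eqref{eq:mesh}. The next lemma shows that the roots do not depend on the choice of~$P$ either.

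\begin{lemma}\label{lem:intrinsic}
Let $A\in\langle P\rangle$ be such that $U_P(A)$ is finitely generated and $\T_*(A,A)\cong\Z$. Then $A$ is a root.
\end{lemma}

\begin{proof}
Let $\ell$ be a prime. The long exact sequences for $A/\ell$ show first that $\T_*(A,A/\ell)$ is~$\F_\ell$ in even degree, and then that $\T_0(A/\ell,A/\ell)=\F_\ell$. So $U_\Rt(A/\ell)$ is an exact $\F_\ell\Rt$-module. By Proposition~\ref{pro:range} and Theorem~\ref{the:abstract}, its ring of even endomorphisms is~$\F_\ell$, so that it is indecomposable. By Lemma~\ref{lem:projective}, it is a shift of $\F_\ell\otimes h_C$ for some $C\in\Rt$. Hence $U_P(A/\ell)$ is concentrated in one parity by Lemma~\ref{lem:brick}. Any $\ell$-torsion in the finitely generated group $\T_*(P_i,A)$ would contribute to both parities of $\T_*(P_i,A/\ell)$. So $U_P(A)$ is torsion-free.
\end{proof}

\section{Positive spaces}\label{sec:positive}

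Now let $\T=\KK(X)$. We give subsets $Y\subseteq X$ the induced order. Subsets of positive spaces are positive. Let $\Sub_Y$ be the triangulated subcategory generated by $R_y$ for $y\in Y$, without adding retracts or infinite coproducts.

\begin{lemma}\label{lem:forms}
If a $Q$-system~$P$ generates~$\Sub_Y$, then $q_Y$ and~$q_Q$ are equivalent over~$\Z$. In particular, $Y$ is positive if and only if $Q$ is Dynkin.
\end{lemma}

\begin{proof}
The families $(R_y)$ and~$(P_i)$ both generate the Grothendieck group of~$\Sub_Y$. Their Gram matrices for~$\chi$ are unitriangular in a suitable order, so both are bases. In the basis~$(R_y)$, the form $v\mapsto\chi(v,v)$ is~$q_Y$ by~\eqref{eq:incidence}. The Gram matrix~$T$ of~$(P_i)$ counts paths, so that $1-T^{-1}$ is the adjacency matrix of~$Q$. In the coordinates $d_i=\chi(P_i,v)$, we get $\chi(v,v)=d^{\mathrm t}T^{-1}d=q_Q(d)$.
\end{proof}

\begin{proposition}\label{pro:induction}
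Let $Y\subseteq X$ be nonempty and connected, and assume that all proper subsets of~$Y$ are positive. Then $\Sub_Y$ is generated by a $Q$-system for a connected quiver~$Q$. If $Y$ is positive, the system may be chosen so that each~$R_y$ with $y\in Y$ is a root.
\end{proposition}

\begin{proof}
We use induction on~$|Y|$. The case $|Y|=1$ is trivial.

Suppose first that the comparability graph of~$Y$ contains an induced cycle of length at least four. The two neighbours of a point on the cycle are incomparable, so that the point lies either below both or above both. Hence the cycle has even length, and $q_Y$ vanishes on the vector with entries $\pm1$ alternating along it. So the cycle is not positive and must be all of~$Y$. By~\eqref{eq:incidence}, the objects~$R_y$ already form a system for this cycle with the alternating orientation.

Now suppose that there is no such cycle. By Dirac's theorem~\cite{Dirac}, there is a point $x\in Y$ whose neighbours are pairwise adjacent. So they form a chain, and $Y'=Y\setminus\{x\}$ is connected. By the induction hypothesis and Lemma~\ref{lem:forms}, $\Sub_{Y'}$ is generated by a system~$P'$ for a connected Dynkin quiver, such that each~$R_y$ with $y\in Y'$ is a root.

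Let $m$ be the largest element of~$Y$ below~$x$ and $n$ the smallest one above~$x$. At least one of them exists. If the other one does not, we put $R_m=0$ or $R_n=0$, respectively. Choose a morphism of exact triangles
\[
  \begin{array}{ccccccc}
    R_m&\longrightarrow&R_x&\longrightarrow&V&\longrightarrow&\Sigma R_m\\
    \|&&\downarrow&&\phantom{\scriptstyle\varphi}\downarrow{\scriptstyle\varphi}&&\|\\
    R_m&\longrightarrow&R_n&\longrightarrow&N&\longrightarrow&\Sigma R_m
  \end{array}
\]
whose left square consists of the maps in~\eqref{eq:incidence}. For $y\in Y'$, we have $y\le x$ if and only if $y\le m$, and $x\le y$ if and only if $n\le y$. The first fact implies $\T_*(R_y,V)=0$. The second one and the Five Lemma imply that $\varphi$ induces an isomorphism on $\T_*({-},R_y)$. Hence
\begin{equation}\label{eq:leaf}
  \T_*(B,V)=0,\qquad\varphi^*\colon\T_*(N,B)\xrightarrow{\cong}\T_*(V,B)\qquad\text{for all }B\in\Sub_{Y'}.
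\end{equation}
Since $\T_*(R_x,R_m)=0$, we also get $\T_*(V,V)\cong\T_*(R_x,V)\cong\T_*(R_x,R_x)=\Z$.

The object~$N$ is a root of~$P'$. This follows from Lemma~\ref{lem:cone} if both $m$ and~$n$ exist, and otherwise $N$ is $R_n$ or~$\Sigma R_m$. Reflections do not change the roots. So we may assume that $\Sigma^kN=P'_i$ for some $i$ and~$k$, by Proposition~\ref{pro:roots}. Add one vertex and one arrow from it to~$i$, and attach the object $\Sigma^kV$ and the morphism $\Sigma^k\varphi$ to them. By~\eqref{eq:leaf}, this gives a $Q$-system~$P$ for a connected quiver~$Q$. It generates~$\Sub_Y$.

Finally, let $Y$ be positive, so that $Q$ is Dynkin by Lemma~\ref{lem:forms}. The objects~$R_y$ for $y\in Y'$ are roots of~$P$ by~\eqref{eq:leaf}, and $V$ is a root. If $m$ does not exist, then $R_x\cong V$. Otherwise, $R_x$ is the cone of the boundary map $\Sigma^{-1}V\to R_m$. This map generates $\T_*(\Sigma^{-1}V,R_m)\cong\Z$ because $\T_*(R_x,R_m)=0$. Since $\T_*(R_m,V)=0$, Lemma~\ref{lem:cone} shows that $R_x$ is a root.
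\end{proof}

\begin{corollary}\label{cor:systems}
If $X$ is positive, then $\Sub_X$ is generated by a $Q$-system for a Dynkin quiver~$Q$, and its roots are exactly the finite objects~$C$ with $\KK_*(X;C,C)\cong\Z$. If $X$ is not positive, then there is a $Q$-system of finite objects for a connected quiver~$Q$ that is not Dynkin.
\end{corollary}

\begin{proof}
If $X$ is positive, apply Proposition~\ref{pro:induction} to each component. There are no morphisms between the resulting systems, so their union is a system. Lemma~\ref{lem:intrinsic} describes its roots. If $X$ is not positive, choose a minimal subset that is not positive. It is connected, so that Proposition~\ref{pro:induction} and Lemma~\ref{lem:forms} apply to it.
\end{proof}

\section{Obstructions to finite invariants}\label{sec:negative}

The following proposition says that a complete finite invariant must contain every finite object, at least rationally.

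\begin{proposition}\label{pro:obstruction}
Let $\mathfrak F\subseteq\T$ be a triangulated subcategory of compact objects whose morphism groups are finitely generated modules over $\Z[1/r]$ for some $r\ge1$. Let $\D\subseteq\mathfrak F$ be a finite set and $M\in\mathfrak F$. Assume that no nonzero integer multiple of~$\id_M$ factors through an object of $\add\D$. Then there are $A,B\in\mathfrak F$ with $U_\D(A)\cong U_\D(B)$ and $A\not\cong B$, such that $\T_*(F,A)$ and $\T_*(F,B)$ are finite for all $F\in\mathfrak F$.
\end{proposition}

\begin{proof}
By finite generation, there is a morphism $F_0\to M$ with $F_0\in\add\D$ that is surjective on~$U_\D$. Complete it to an exact triangle
\[
  F_0\to M\xrightarrow{\eta}M'\to\Sigma F_0.
\]
Then $\eta$ is a phantom map. It has infinite order, because $k\eta=0$ means that $k\cdot\id_M$ factors through~$F_0$. Choose a prime $\ell\nmid r$ such that $\eta\notin\ell\cdot\T_*(M,M')$ and such that the groups $\T_*(M,M')$ and $\T_*(D,M)$ for $D\in\D$ have no $\ell$-torsion. All but finitely many primes will do.

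Let $N=\Sigma^{-1}(M/\ell)$ and $N'=M'/\ell$, with the canonical maps $\beta\colon N\to M$ and $\rho\colon M'\to N'$. The image of $U_\D(\beta)$ is the $\ell$-torsion in $U_\D(M)$. So $\beta$ is a phantom map. It induces an isomorphism
\[
  \T_*(M,M')/\ell\cdot\T_*(M,M')\cong\T_*(N,M').
\]
Thus $\eta\beta\ne0$, and $\ell$ annihilates $\T_*(N,M')$. The latter fact implies that composition with~$\rho$ is injective on this group. So $\delta=\rho\eta\beta\colon N\to N'$ is nonzero.

Let $A$ be the cone of~$\delta$ and $B=N'\oplus\Sigma N$. For $F\in\mathfrak F$, the groups $\T_*(F,N)$ and $\T_*(F,N')$ are finite. Hence so are $\T_*(F,A)$ and $\T_*(F,B)$. The map $\delta_*\colon\T_*(N,N)\to\T_*(N,N')$ is nonzero, so that $\T_*(N,A)$ has fewer elements than $\T_*(N,B)$. Thus $A\not\cong B$.

It remains to compare the invariants. Let $A'$ be the cone of~$\beta$. The maps $\id_N$ and~$\rho\eta$ extend to a morphism of triangles. Since $\beta$ and~$\delta$ are phantom maps, it gives a morphism of extensions
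\[
  \begin{array}{ccccc}
    U_\D(M)&\into&U_\D(A')&\prto&U_\D(\Sigma N)\\
    \downarrow&&\downarrow&&\|\\
    U_\D(N')&\into&U_\D(A)&\prto&U_\D(\Sigma N).
  \end{array}
\]
The left vertical map vanishes because $\eta$ is a phantom map. So the middle one descends to a section of the lower extension, and $U_\D(A)\cong U_\D(B)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:UCT}]
By Corollary~\ref{cor:systems}, $\Rt_X$ is the set of roots of a Dynkin system that generates $\B(X)$. Proposition~\ref{pro:roots} and Lemma~\ref{lem:forms} give the bijection with the pairs~$\pm v$. Proposition~\ref{pro:range} describes the range of the invariant and provides projective resolutions of length~$1$. Then Theorem~\ref{the:abstract} gives the exact sequence and the lifting of isomorphisms. If $\D\subseteq\Rt_X$ omits~$C$, then no nonzero multiple of~$\id_C$ factors through $\add\D$ by~\eqref{eq:loops}. So $U_\D$ does not classify $\B(X)$ by Proposition~\ref{pro:obstruction}.
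\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:criterion}]
We have just proved (1)$\Rightarrow$(2). The implication (2)$\Rightarrow$(3) follows from Theorem~\ref{the:abstract}, and (3)$\Rightarrow$(4) is trivial.

Assume that $X$ is not positive, and let $\D$ be any finite set of finite objects. Let $P$ be a $Q$-system as in the second part of Corollary~\ref{cor:systems}. By Gabriel's theorem~\cite{BGP}, $Q$ has infinitely many indecomposable finite-dimensional modules over~$\Q$. Only finitely many of them are direct summands of the finite-dimensional modules $U_P(D)\otimes\Q$ for $D\in\D$, where we forget the grading. Choose one that is not, and write it as $L\otimes\Q$ for a lattice~$L$. Lifting~\eqref{eq:standard} gives a finite object~$M$ with $U_P(M)\cong L$.

If a nonzero multiple of~$\id_M$ factored through $\add\D$, then $L\otimes\Q$ would be a direct summand of a finite sum of the modules $U_P(D)\otimes\Q$. This contradicts the Krull--Schmidt theorem. So Proposition~\ref{pro:obstruction}, applied to the category of finite objects, shows that (4) fails.
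\end{proof}

\begin{corollary}\label{cor:classification}
Consider the stable, separable, nuclear, $\mathcal O_\infty$-absorbing $\Cst$-algebras with primitive ideal space~$X$ whose simple subquotients belong to the bootstrap class. If $X$ is positive, then $U_{\Rt_X}$ induces a bijection between their isomorphism classes over~$X$ and the isomorphism classes of countable exact $\Lambda$-modules. Otherwise, no finite invariant classifies them.
\end{corollary}

\begin{proof}
These algebras belong to $\B(X)$, and each object of $\B(X)$ is $\KK(X)$-equivalent to one of them \cite[Sections 4 and~5]{MNboot}. By Kirchberg's theorem \cite{Kirchberg,Gabe}, two of them are isomorphic over~$X$ if and only if they are $\KK(X)$-equivalent. Now apply Theorems \ref{the:criterion} and~\ref{the:UCT}.
\end{proof}

\begin{example}
If $X$ is positive and connected with $n$ points, then $\Rt_X$ has $n(n+1)/2$ elements in type~$\mathrm A_n$, $n(n-1)$ elements in type~$\mathrm D_n$, and $36$, $63$ or~$120$ elements in type $\mathrm E_6$, $\mathrm E_7$ or~$\mathrm E_8$.

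A unique path space is one whose Hasse diagram has at most one directed path between any two points. For such a space, the objects~$R_x$ form a system for the Hasse diagram. So $X$ is positive if and only if this diagram is Dynkin. For all other unique path spaces, the obstruction class of~\cite{BM} cannot be replaced by finitely many K-theory groups.

The only graph with at most four vertices and an eigenvalue at most~$-2$ is the square. So among the spaces with at most four points, a finite invariant exists for all but the pseudo-circle, which has two open points lying above two closed points.
\end{example}

\section{Actions of finite groups}\label{sec:groups}

Let a finite group~$G$ act on~$X$. A $G$-$\Cst$-algebra over~$X$ is a $\Cst$-algebra~$A$ over~$X$ with a $G$-action such that $g\cdot A(U)=A(gU)$. The group $\KK^G(X;A,B)$ is defined by those equivariant Kasparov cycles whose bimodule~$\mathcal E$ satisfies $A(U)\cdot\mathcal E\subseteq\mathcal E\cdot B(U)$ for all open sets~$U$. This condition concerns only the bimodule, and it is preserved by tensor products, restriction and induction. Hence the arguments in \cite{MNbc,MNboot} carry over and give the following facts.

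The category $\KK^G(X)$ is triangulated and has countable coproducts. The tensor product with objects of $\KK^G$ is exact in each variable and preserves coproducts. For $H\subseteq G$, the functors $\Res^G_H$ and~$\Ind_H^G$ are exact, preserve coproducts, and are adjoint on both sides. They satisfy the double coset formula and the usual projection formulas for the tensor product. If $x$ lies in the fixed point set~$X^H$, then
\begin{equation}\label{eq:equivariant}
  \KK^H_*(X;R_x,A)\cong\K^H_*(A(U_x)).
\end{equation}
Indeed, a cycle for the left-hand side reduces to a cycle with coefficients in $A(U_x)$.

Let $\B^G(X)$ be the localising subcategory generated by $\Ind_H^GR_x$ for $H\subseteq G$ and $x\in X^H$. For a one-point space, this is the usual equivariant bootstrap class~\cite{MNa1}. Restriction preserves these classes by the double coset formula. Finite objects are defined as before, and the morphism groups between them are finitely generated by~\eqref{eq:equivariant}.

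Let $r=|G|$ and let $\UHF$ be the UHF algebra of type~$r^\infty$ with the trivial action. The $r$-divisible objects form a localising subcategory~$\T$ of $\KK^G(X)$. Since $\UHF$ is the homotopy colimit of the multiplications by~$r$ on~$\C$, we have $B\cong\UHF\otimes B$ and
\[
  \KK^G_*(X;\UHF\otimes A,B)\cong\KK^G_*(X;A,B)\qquad\text{for }B\in\T;
\]
compare \cite[Section~4]{MNa1}. Let $\mathfrak F$ be the thick subcategory generated by $\UHF\otimes F$ for the finite objects~$F$. Its objects are compact in~$\T$, and its morphism groups are finitely generated over $\Z[1/r]$. By a \emph{finite invariant} on~$\T$, we mean~$U_\D$ for a finite set $\D\subseteq\mathfrak F$. This includes the restrictions to~$\T$ of the invariants defined by finite objects of $\KK^G(X)$.

\begin{proof}[Proof of Theorem~\ref{the:groups}]
Assume first that $X$ is not positive, and let $\D\subseteq\mathfrak F$ be finite. Choose $P$, $L$ and~$M$ as in the proof of Theorem~\ref{the:criterion}, now avoiding the summands of $U_P(\Res^G_1D)\otimes\Q$ for $D\in\D$. The restriction of $\UHF\otimes\Ind_1^GM$ to the trivial group has $\UHF\otimes M$ as a retract. So no nonzero multiple of the identity of $\UHF\otimes\Ind_1^GM$ factors through $\add\D$. By Proposition~\ref{pro:obstruction}, $U_\D$ does not classify the $r$-divisible objects of $\B^G(X)$.

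Now let $X$ be positive. We use the idempotents that also appear in \cite{MNa1,BDM}. For a cyclic subgroup $H\subseteq G$, let $e_H\in R(H)[1/r]$ be the idempotent whose character is~$1$ on the generators of~$H$ and~$0$ elsewhere. The ring $S_H=e_HR(H)[1/r]$ is obtained from $\Z[1/r]$ by adjoining a primitive $|H|$th root of unity, so it is a Dedekind domain. Let $D_H\in\KK^H$ be the retract of~$\UHF$ defined by~$e_H$. Its restriction to any proper subgroup of~$H$ vanishes.

The space~$X^H$ is positive. A $\Cst$-algebra over~$X^H$ with the trivial action is an $H$-$\Cst$-algebra over~$X$. So we get an exact functor
\[
  \Psi_H\colon\KK(X^H)\to\KK^H(X),\qquad C\mapsto D_H\otimes C.
\]
For finite objects $C,C'$, the natural map
\[
  S_H\otimes\KK_*(X^H;C,C')\to\KK^H_*(X;\Psi_HC,\Psi_HC')
\]
is an isomorphism. For the generators, this follows from~\eqref{eq:equivariant}. The general case follows by the Five Lemma because $S_H$ is flat over~$\Z$. Thus modules over $\D_H=\Psi_H(\Rt_{X^H})$ are the same as $S_H\Rt_{X^H}$-modules. We claim that the finite set
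\[
  \D=\{\Ind_H^GD: H\subseteq G\text{ cyclic},\ D\in\D_H\}\subseteq\mathfrak F
\]
has the required properties.

Let $A\in\B^G(X)$ be $r$-divisible and put $A_H=D_H\otimes\Res^G_HA$. Tensoring with~$D_H$ kills the generators of $\B^H(X)$ that are induced from proper subgroups, and it maps the other ones to $\Psi_H(R_x)$. Hence $A_H\in\langle\D_H\rangle$. The module $U_{\D_H}(A_H)$ is exact because $\Psi_H$ is an exact functor. By Proposition~\ref{pro:range} and Theorem~\ref{the:abstract}, there is an exact triangle
\[
  F_1\to F_0\to A_H\xrightarrow{\psi}\Sigma F_1,
\]
where $\psi$ is a phantom map for~$\D_H$ and $F_0,F_1$ are retracts of countable coproducts of objects in $\add\D_H$.

We show that $\Ind_H^G\psi$ is a phantom map for~$\D$. Let $J\subseteq G$ be cyclic, $C\in\Rt_{X^J}$ and $B\in\langle\D_H\rangle$. The double coset formula gives a natural isomorphism
\[
  \KK^G_*(X;\Ind_J^G\Psi_JC,\Ind_H^GB)\cong\bigoplus_{JgH}\KK^{J\cap gHg^{-1}}_*(X;\Psi_JC,{}^gB).
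\]
Both $\Psi_JC$ and~$B$ restrict to zero on proper subgroups. So only the summands with $gHg^{-1}=J$ can be nonzero. Such a summand is $\KK^H_*(X;\Psi_HC',B)$, where $C'$ is the image of~$C$ under the homeomorphism $g^{-1}\colon X^J\to X^H$. This object is finite and has endomorphism ring~$\Z$. So it is a suspension of an element of~$\Rt_{X^H}$, and $\psi$ induces the zero map on the summand. This proves the assertion. Inducing the triangle, we see that $\Ind_H^GA_H$ belongs to $\langle\D\rangle$ and that its invariant has a projective resolution of length~$1$.

Finally, evaluating characters gives Artin's formula
\[
  1=\sum_{H\subseteq G\text{ cyclic}}[G:H]^{-1}\operatorname{ind}_H^G(e_H)\qquad\text{in }R(G)[1/r].
\]
Multiplication by $\operatorname{ind}_H^G(e_H)$ on~$\UHF$ factors through $\Ind_H^GD_H$. So $\UHF$ is a retract of $\bigoplus_H\Ind_H^GD_H$ in $\KK^G$. Tensoring with~$A$ shows that $A$ is a retract of $\bigoplus_H\Ind_H^GA_H$. Hence $A\in\langle\D\rangle$, and $U_\D(A)$ has a projective resolution of length~$1$. Theorem~\ref{the:abstract} now gives the UCT and the classification.
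\end{proof}

\begin{remark}\label{rem:integral}
For the groups treated in~\cite{MNa2}, we can say something without inverting the group order. Let $G$ be cyclic of square-free order, acting trivially on a positive space~$X$. Let $\Rt^G$ and~$\mathfrak K_G$ be the generating set and the ring from~\cite{MNa2}, and let $P$ be a $Q$-system that generates $\B(X)$. The objects $D\otimes P_i$ for $D\in\Rt^G$ generate $\B^G(X)$. As in the proof above, their category ring is the tensor product of~$\mathfrak K_G$ with the path ring of~$Q$. At each vertex of~$Q$, the resulting invariant is an exact $\mathfrak K_G$-module, which has a projective resolution of length~$1$ by \cite[Proposition~4.5]{MNa2}. By~\eqref{eq:standard}, the whole invariant has a projective resolution of length~$2$. So the method of~\cite{BM} classifies $\B^G(X)$ by this invariant together with an obstruction class. We do not determine for which positive spaces this class can be replaced by finitely many further K-theory groups.
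\end{remark}

\end{document}
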